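\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wM}{\widetilde{M}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title[On the nonlinear Rayleigh criterion]{On the nonlinear Rayleigh criterion in a periodic channel: filamentation and inviscid damping for large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two dimensional Euler equation in a periodic channel for vorticities without critical points. This class is open and invariant, and contains a $C^1$ neighborhood of the vorticity of every strictly convex shear flow. We prove, with no smallness assumption, that \emph{every} solution in this class which is not a shear flow filaments: the total length of its vorticity contours tends to infinity along a set of times of density one. For $C^2$ data the $H^2$ norm of the vorticity tends to infinity. The proof is based on criteria for nonlinear inviscid damping of large solutions, which show that roll-up of the fluid is the only obstruction to damping.
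\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Rayleigh \cite{Ray} showed that a shear flow $(b(y),0)$ with $b''\neq0$ has no growing modes. His criterion covers the basic non-monotonic flows, such as the Poiseuille flow, and the linearized dynamics around them is now well understood. The velocity perturbation decays (inviscid damping), and the vorticity perturbation is depleted near the critical point of $b$. This was predicted by Bouchet and Morita \cite{BoMo} and proved by Wei, Zhang and Zhao \cite{WZZ}. Quantitative bounds without symmetry were obtained by Ionescu, Iyer and Jia \cite{IIJ}, and optimal bounds by Beekie, Chen and Jia \cite{BCJ}.

For the nonlinear equation in periodic channels, the damping theorems of \cite{BM,IJ,MZ,HIZ} concern small and very smooth perturbations of monotonic flows. The instabilities found in \cite{DM} show that this perturbative theory does not extend to finite regularity. Damping of bounded vorticity is known in the non-periodic channel \cite{GL}, where the perturbation can be carried to spatial infinity.

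Two other lines of work describe the nonlinear dynamics at finite regularity. The first concerns Yudovich's conjecture that vorticity gradients typically grow without bound. Growth was proved for data with suitable behavior at the boundary \cite{Nad,MSY}, for generic data near stable steady states by Drivas, Elgindi and Jeong \cite{DEJ}, and for Baire generic data on the torus by Alazard and Said \cite{AS}. These theorems leave room for exceptional solutions, for instance quasi-periodic ones. The second line rules out exceptional solutions which are steady in some frame. Steady flows in a channel are shear flows if they have no stagnation points \cite{HN} or if they are laminar \cite{DN}, and smooth traveling waves close to the Poiseuille flow are shear flows \cite{CEW}.

In this paper we take Rayleigh's condition itself as a hypothesis on solutions of the nonlinear equation. For a shear flow the condition says that the vorticity has no critical points, and in this form it is preserved by the Euler evolution. We show that under this condition there are no exceptional solutions, of any amplitude and with any time dependence. We also prove criteria for nonlinear inviscid damping which apply to arbitrary data.

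\subsection{Main equations}
Let $\T:=\R/2\pi\Z$, $M:=\T\times[0,1]$ and $\wM:=\R\times[0,1]$. We call $\{y=0\}$ and $\{y=1\}$ the walls. After a Galilean transformation which makes $\int_Mu^x$ vanish, the Euler equation reads
\begin{equation}\label{Euler}
\left\{\begin{array}{l}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad \omega(0)=\omega_0,\\
u=(u^x,u^y)=(-\partial_y\psi,\partial_x\psi),\qquad \Delta\psi=\omega,\qquad\psi|_{y=0,1}=0.
\end{array}\right.
\end{equation}

We use the following standard facts, see \cite{Yud,MP,DE}. For $f\in L^\infty(M)$ the associated velocity $u_f$ is log-Lipschitz, and $\|u_f\|_{W^{1,4}}\lesssim\|f\|_{L^\infty}$. There is a unique global solution $S_tf$ with data $f$. Its particle flow $\Phi_t^f$ consists of area preserving homeomorphisms, which we lift to $\wM$, and $(S_tf)\circ\Phi^f_t=f$. If $B$ is a closed ball of $L^\infty(M)$ with the weak-$\ast$ topology, then the maps
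\begin{equation}\label{cont}
f\mapsto u_f\in C(M),\qquad (t,f)\mapsto S_tf\in B,\qquad (t,f)\mapsto\Phi_t^f-{\rm Id}\in C(M)
\end{equation}
are continuous on $B$ and on $\R\times B$. If $f\in C^k(M)$ with $k\in\{1,2\}$, then $S_tf$, $u_{S_tf}$ and $\Phi_t^f$ depend continuously on $t$ in $C^k$. We drop the index $f$ when $f=\omega_0$. Since $\int_M\partial_x\psi\,\Delta\psi=0$, we have the conservation law
\begin{equation}\label{mom}
\int_My\,\omega(t)=\int_My\,\omega_0.
\end{equation}

We measure the distance to the shear flows by
\[
d(f):=\big\|u_f-(\overline{u^x_f},0)\big\|_{L^\infty(M)},\qquad \overline{g}(y):=\frac1{2\pi}\int_\T g(x,y)\,dx.
\]
The function $d$ is continuous on $B$. The conditions $d(f)=0$, $u_f^y=0$ and $\partial_xf=0$ are equivalent.

\subsection{The main results}
Our hypothesis is the following nonlinear form of Rayleigh's criterion.

\begin{assumption}\label{Ray}
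The initial vorticity satisfies $\omega_0\in C^1(M)$ and $\nabla\omega_0\neq0$ at every point of $M$.
\end{assumption}

The main result is the following. Recall that $\|\nabla\omega\|_{L^1}$ is the integral over $c\in\R$ of the length of $\{\omega=c\}$.

\begin{theorem}\label{main}
Suppose that $\omega_0$ satisfies Assumption \ref{Ray} and is not independent of $x$. Then the solution of \eqref{Euler} has the following properties.

(i) Filamentation: for every $N<\infty$,
\begin{equation}\label{fil}
\lim_{T\to\infty}\frac1T\,\big|\{t\in[0,T]:\ \|\nabla\omega(t)\|_{L^1(M)}\le N\}\big|=0.
\end{equation}

(ii) No return: if $\omega_0\in C^2(M)$, then
\begin{equation}\label{noret}
\lim_{t\to\infty}\|\omega(t)\|_{H^2(M)}=\infty.
\end{equation}

(iii) Growth rate: if $\omega_0\in C^2(M)$ is constant on each wall, then there is $c>0$ such that for all $t\ge0$,
\begin{equation}\label{rate}
\sup_{0\le s\le t}\|\omega(s)\|_{H^2(M)}\ge c\,t^{1/3}.
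\end{equation}
\end{theorem}

To state the damping criteria we need two measures of roll-up. If $\omega_0\in C^1(M)$ and $e_0$ is a measurable unit vector field on $M$, let
\begin{equation}\label{Theta}
\Theta(t,a):=\text{the increment of }\arg\big(D\Phi_s(a)e_0(a)\big)\text{ over }s\in[0,t].
\end{equation}
If only $\omega_0\in L^\infty(M)$, we use pairs of particles. For $a\in M$ let $\Sigma_a:=\wM-a\subset\R^2$. For $\zeta\in\Sigma_a\setminus\{0\}$ set
\begin{equation}\label{ZW}
Z_t(a,\zeta):=\Phi_t(a+\zeta)-\Phi_t(a),\qquad W_t(a,\zeta):=\text{the increment of }\arg Z_s(a,\zeta)\text{ over }[0,t],
\end{equation}
and define
\begin{equation}\label{Lambda}
\Lambda_t(a):=\sup_{\zeta\in\Sigma_a\setminus\{0\}}|W_t(a,\zeta)|\min\{1,|Z_t(a,\zeta)|\}.
\end{equation}
For a shear flow, $|\Theta|\le\pi$ and $\Lambda_t\le\pi$ for all times.

\begin{theorem}\label{damp}
(i) Let $\omega_0\in C^1(M)$. For every $e_0$ and every $T\ge0$,
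\begin{equation}\label{L4}
\int_0^T\|u^y(t)\|_{L^2}^4\,dt\le\frac{\|\omega_0\|_{L^2}^2}{16}\int_M\omega_0(a)\,\Theta(T,a)\,da.
\end{equation}
If $\liminf_{t\to\infty}\|\Theta(t)\|_{L^1}<\infty$, then we have the inviscid damping statements
\begin{equation}\label{ID}
\int_0^\infty\|u^y(t)\|_{L^2}^4\,dt<\infty,\qquad\lim_{t\to\infty}d(\omega(t))=0.
\end{equation}

(ii) Let $\omega_0\in C^1(M)$. Suppose there are times $t_n\to\infty$ and unit vectors $v_n$ such that $\nabla\omega(t_n)$ takes no value in the ray $\{\lambda v_n:\lambda\ge0\}$. Then \eqref{ID} holds.

(iii) Let $\omega_0\in L^\infty(M)$. Let $\mathcal T\subset[0,\infty)$ be a measurable set on which $\Lambda_t$ is bounded in measure, that is,
\begin{equation}\label{tight}
\lim_{N\to\infty}\ \sup_{t\in\mathcal T}\,\big|\{a\in M:\Lambda_t(a)>N\}\big|=0.
\end{equation}
Then
\begin{equation}\label{IDmean}
\lim_{T\to\infty}\frac1T\int_{\mathcal T\cap[0,T]}d(\omega(t))\,dt=0.
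\end{equation}
\end{theorem}

\subsection{Remarks and main ideas of proof}
We make three comments on these theorems.

\emph{First}, Theorem \ref{main} applies to all $C^1$ small vorticity perturbations of a shear flow with $b''\ne0$. This includes the flows with $b''>0$ which are the model case of \cite{IIJ}. It also applies to data far from any shear flow, and to data which are constant on the walls, where no contour is attached to the boundary. By \eqref{fil}, the only traveling, time periodic or quasi-periodic $C^1$ solutions satisfying Assumption \ref{Ray} are shear flows. By \eqref{fil} and the ergodic theorem, every invariant probability measure on this class is carried by shear flows. Some such hypothesis is needed, since there are non-shear traveling waves arbitrarily close to the Poiseuille vorticity in $H^s$ for $s<3/2$, see \cite{CL}.

\emph{Second}, the hypotheses of Theorem \ref{damp} allow arbitrarily strong mixing by a shear. For example, if $\partial_yg>0$ then the gradient of $g(x-tb(y),y)$ never lies in the ray $\{(0,-\lambda):\lambda\ge0\}$, for any $b$ and any $t$.

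\emph{Third}, Theorem \ref{main} is unconditional, but Theorem \ref{damp} is a criterion. We do not prove that roll-up is absent for small perturbations, nor that the profile $\overline{u^x}(t,\cdot)$ converges. We do not expect the exponent in \eqref{rate} to be optimal.

We now describe the proof. The starting point is that $\int_M\omega_0\Theta(t)$ is nondecreasing. This is a variant of the rotation virial of Alazard and Said \cite{AS}, who use the angle in the polar decomposition of $D\Phi_t$ to show that $D\Phi_t$ is unbounded on the torus. The two functionals differ by a bounded quantity, and both formulas come from the transport of vorticity and the identity $\int\det\nabla u=0$. We use the angle of a material direction and bound the production term from below by $\|\det\nabla u\|_{L^1}^2$. In the channel this quantity controls the distance to the shear flows. The argument is in the spirit of E.~Hopf's rigidity theorem \cite{Hopf}, see also \cite{BP}.

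A vorticity contour which goes around the channel cannot turn many times unless it has large total curvature. This leads to \eqref{noret} and \eqref{rate}.

The proof of \eqref{fil} is harder, because the length of a contour does not control its tangent angle: a short curve can contain very small spirals with many turns. Length does control the winding of pairs of particles at a positive distance. We therefore pass to a stationary limit of the solution, and show that bounded winding of pairs forces the infinitesimal rotation of the limit to vanish on average. The comparison of these two kinds of rotation goes back to the work of Gambaudo and Ghys \cite{GG} on the Ruelle invariant \cite{Rue}. Our key observation is that an infinitesimal rotation shifts the extreme quantiles, with respect to area, of the winding around a particle. This is incompatible with stationarity, see Lemma \ref{zero}.

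\subsection{Notations}
We write $v^\perp:=(-v_2,v_1)$ and $\nabla u:=(\partial_ju^i)_{ij}$. For a matrix, $|A|$ is the Hilbert--Schmidt norm. We write $|E|$ for Lebesgue measure, and $x(z),y(z)$ for the coordinates of a point $z$. The \emph{winding} of a path about a point $z$ is the increment of $\arg(\cdot-z)$ along the path. Implicit constants may depend on $\omega_0$, but never on time.

\section{The monotonicity formula}

\subsection{Two elementary identities}

\begin{lemma}\label{alg}
Let $A$ be a real traceless $2\times2$ matrix, let $\omega_A:=A_{21}-A_{12}$, and let $e$ be a unit vector. Then
\begin{equation}\label{alg1}
\omega_A\,(e^\perp\cdot Ae)=|Ae|^2+\det A,\qquad |A|^2=\omega_A^2-2\det A,\qquad|\det A|\le|A|\,|Ae|.
\end{equation}
\end{lemma}

\begin{proof}
All terms are invariant under rotations, so we may take $e=(1,0)$. Then $\det A=-A_{11}^2-A_{12}A_{21}$, $|Ae|^2=A_{11}^2+A_{21}^2$ and $e^\perp\cdot Ae=A_{21}$, which give the two identities. The inequality follows from $|\det A|\le|Ae||Ae^\perp|$.
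\end{proof}

Suppose that $A(t)$ is traceless and locally integrable, and that $\xi\ne0$ solves $\xi'=A\xi$. Then
\begin{equation}\label{angle}
(\arg\xi)'=e^\perp\cdot Ae,\qquad e:=\xi/|\xi|.
\end{equation}
The Wronskian of two solutions is constant. Therefore \emph{the increments of the arguments of two solutions over the same interval differ by less than $\pi$}. In particular, since $D\Phi_t$ preserves the direction $(1,0)$ at points of the walls, we have for every $e_0$
\begin{equation}\label{wall}
|\Theta(t,p)|<\pi\qquad\text{if $p$ lies on a wall.}
\end{equation}

\begin{lemma}\label{null}
Let $f\in L^\infty(M)$ and $u=u_f$. Then
\begin{equation}\label{null1}
\int_M\det\nabla u=0,\qquad\|\nabla u\|_{L^2}=\|f\|_{L^2},\qquad\|u^y\|_{L^2}^2=\int_My(1-y)\det\nabla u.
\end{equation}
\end{lemma}

\begin{proof}
By approximation in $L^2$ we may assume that $f$ is smooth. We have
\[
\det\nabla u=\partial_y(u^y\partial_xu^x)-\partial_x(u^y\partial_yu^x).
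\]
Since $\partial_xu^x=-\partial_yu^y$ and $u^y=0$ on the walls, for smooth $g$ we get
\[
\int_Mg(y)\det\nabla u=\int_Mg'(y)\,u^y\partial_yu^y=-\frac12\int_Mg''(y)\,(u^y)^2.
\]
Take $g=1$ and $g=y(1-y)$. The remaining identity follows from \eqref{alg1}.
\end{proof}

\subsection{Damping of classical solutions}

\begin{proposition}\label{mono}
Let $\omega_0\in C^1(M)$ and let $e(t,a)$ be the unit vector in the direction of $D\Phi_t(a)e_0(a)$. Then
\begin{equation}\label{mono1}
\frac{d}{dt}\int_M\omega_0\,\Theta(t)\,da=\mathcal D(t):=\int_M\big|\nabla u(t,\Phi_t(a))\,e(t,a)\big|^2\,da,
\end{equation}
and
\begin{equation}\label{mono2}
16\,\|u^y(t)\|_{L^2}^4\le\|\omega_0\|_{L^2}^2\,\mathcal D(t).
\end{equation}
\end{proposition}

\begin{proof}
Let $A=\nabla u(t,\Phi_t(a))$, so that $\omega_A=\omega_0(a)$. By \eqref{angle} and \eqref{alg1} we have $\omega_0\partial_t\Theta=|Ae|^2+\det A$. We integrate in $a$ and use \eqref{null1} to get \eqref{mono1}. By \eqref{null1} and \eqref{alg1},
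\[
4\|u^y\|_{L^2}^2\le\|\det\nabla u\|_{L^1}\le\|\nabla u\|_{L^2}\mathcal D^{1/2}=\|\omega_0\|_{L^2}\mathcal D^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{damp} (i) and (ii)]
The bound \eqref{L4} follows from Proposition \ref{mono}, and it implies the first statement in \eqref{ID}. Since $\|\partial_tu\|_{L^2}\le\|u\cdot\nabla u\|_{L^2}\lesssim1$, it follows that $\|u^y(t)\|_{L^2}\to0$. Thus every weak-$\ast$ limit point of $\omega(t)$ is independent of $x$, and $d(\omega(t))\to0$ by continuity of $d$.

In case (ii) the vorticity has no critical points. We take $e_0=\nabla^\perp\omega_0/|\nabla\omega_0|$ and recall that
\begin{equation}\label{transp}
\nabla^\perp\omega(t,\Phi_t(a))=D\Phi_t(a)\nabla^\perp\omega_0(a).
\end{equation}
Let $\theta(t,z)$ be a continuous branch of $\arg\nabla^\perp\omega(t,z)$ on $\R\times\wM$. Then $\Theta(t,a)=\theta(t,\Phi_t(a))-\theta(0,a)$. By hypothesis $\theta(t_n,\cdot)$ has oscillation at most $2\pi$. The difference $\theta(t,z+(2\pi,0))-\theta(t,z)$ is a constant, so it is zero, and $\theta(0,\cdot)$ is bounded. Together with \eqref{wall} this gives $|\Theta(t_n,a)|\le3\pi+{\rm osc}\,\theta(0,\cdot)$, and part (i) applies.
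\end{proof}

\section{Inviscid damping for bounded vorticity}

In this section we prove Theorem \ref{damp} (iii). Let $B$ be the ball of radius $\|\omega_0\|_{L^\infty}$ in $L^\infty(M)$, with the weak-$\ast$ topology. It is compact and metrizable.

\subsection{The stationary limit}
For $f\in B$ we extend $u_f$ to a doubly periodic field on $\R^2$, by reflecting $u_f^x$ evenly and $u_f^y$ oddly across the walls. The extension is divergence free, log-Lipschitz, and belongs to $W^{1,4}_{\rm loc}$. Then \eqref{ZW} defines $Z_t^f(a,\zeta)$ and $W_t^f(a,\zeta)$ for all $\zeta\in\R^2\setminus\{0\}$, and by \eqref{cont} they are continuous in $(t,f,a,\zeta)$. The map $Z_t^f(a,\cdot)$ is an area preserving homeomorphism of $\R^2$. It fixes $0$, maps $\Sigma_a$ onto $\Sigma_{\Phi^f_t(a)}$, and satisfies $|Z_t^f-\zeta|\lesssim|t|$. For each $r>0$ the function $W_t^f$ is bounded on $\{|\zeta|\ge r\}$, uniformly in $f$, $a$ and bounded $t$.

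We record the winding of all particles around a given one by a measure. Let $\mathcal M$ be the set of nonnegative Radon measures $m$ on $\R^2_\zeta\times\R_w$ such that $m(E\times\R)\le|E|$ for all Borel sets $E$. With the vague topology, $\mathcal M$ and $\mathcal P:=M\times\mathcal M$ are compact and metrizable. Define $P_t^f:\mathcal P\to\mathcal P$ by $P_t^f(a,m):=(\Phi_t^f(a),m')$, where $m'$ is the image of $m$ under
\[
(\zeta,w)\mapsto\big(Z_t^f(a,\zeta),\,w+W_t^f(a,\zeta)\big).
\]

The map $P^f_t(a,m)$ is continuous in $(t,f,a,m)$. Indeed, let $g\in C_c(\R^2\times\R)$. Inserting in $\int g(Z_t^f,w+W_t^f)\,dm$ a continuous cutoff which vanishes for $|\zeta|\le r$ and equals $1$ for $|\zeta|\ge2r$ changes the integral by $O(r^2)$. The new integrand is jointly continuous, and for bounded $t$ it is supported in a fixed compact set. Since windings add up in time,
\[
F_t(f,a,m):=\big(S_tf,P_t^f(a,m)\big)
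\]
is a continuous flow on $B\times\mathcal P$.

Let $\mathcal P_\infty$ be the Borel set of $(a,m)\in\mathcal P$ such that
\begin{enumerate}
\item[(P1)] the $\zeta$-marginal of $m$ is Lebesgue measure on $\Sigma_a$;
\item[(P2)] for every $r>0$, the function $w$ is $m$-essentially bounded on $\{|\zeta|\ge r\}$.
\end{enumerate}
By the properties of $Z$ and $W$ listed above, $P_t^f(\mathcal P_\infty)=\mathcal P_\infty$. Let $\mathcal P_N\subset\mathcal P_\infty$ be the set where (P1) holds and $|w|\min\{1,|\zeta|\}\le N$ on the support of $m$. This set is closed. Indeed, the support condition is closed, and under this condition $\int\varphi(\zeta)\,dm$ is continuous in $m$ for every $\varphi\in C_c(\R^2\setminus\{0\})$.

\begin{lemma}\label{KB}
Assume that \eqref{tight} holds and \eqref{IDmean} fails. Then there is an $F_t$-invariant probability measure $\mu$ on $B\times\mathcal P$ such that

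(a) $(a,m)\in\mathcal P_\infty$ almost surely;

(b) the variables $f$ and $a$ are independent, and $a$ is uniformly distributed on $M$;

(c) $d(f)>0$ with positive probability.
\end{lemma}

\begin{proof}
The space $\mathcal X:=B\times{\rm Prob}(\mathcal P)$ is compact and metrizable. It carries the continuous flow $(f,\Pi)\mapsto(S_tf,(P_t^f)_\#\Pi)$. Let $\Pi_0$ be the law of $(a,\mathbf 1_{\Sigma_a}d\zeta\otimes\delta_0)$, where $a$ is uniformly distributed on $M$, and let $(\omega(t),\Pi_t)$ be the orbit of $(\omega_0,\Pi_0)$. By \eqref{Lambda} and \eqref{tight} there are numbers $\eta_N\to0$ such that $\Pi_t(\mathcal P_N)\ge1-\eta_N$ for all $t\in\mathcal T$ and $N\in\mathbb N$.

Since $d$ is bounded and \eqref{IDmean} fails, there are $\varepsilon>0$ and $T_n\to\infty$ such that the orbit spends a time at least $\varepsilon T_n$, during $[0,T_n]$, in the set
\[
\mathcal C:=\big\{(f,\Pi):\ d(f)\ge\varepsilon,\ \ \Pi(\mathcal P_N)\ge1-\eta_N\text{ for all }N\in\mathbb N\big\}.
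\]
This set is closed, because each $\mathcal P_N$ is closed. Let $\nu$ be a limit point of the measures $T_n^{-1}\int_0^{T_n}\delta_{(\omega(t),\Pi_t)}\,dt$. Then $\nu$ is invariant and $\nu(\mathcal C)\ge\varepsilon$. The $a$-marginal of $\Pi$ is uniform for $\nu$-a.e.\ $(f,\Pi)$, since this is a closed condition which holds along the orbit.

The Borel set $\mathcal G:=\{(f,\Pi):\Pi(\mathcal P_\infty)=1\}$ is invariant and contains $\mathcal C$. The measure
\[
\mu:=\frac{1}{\nu(\mathcal G)}\int_{\mathcal G}\delta_f\otimes\Pi\ d\nu(f,\Pi)
\]
has all the stated properties.
\end{proof}

\subsection{Bounds on the mean rotation}
Fix an invariant measure $\mu$ satisfying (a) and (b), and write $\E$ for integration against $\mu$. We define $f(a)$ and $\nabla u_f(a)$ as Borel functions of $(f,a)$ by taking upper limits of averages over small discs. Set
\[
A(t):=\nabla u_{S_tf}(\Phi_t^f(a)).
\]
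By (b), invariance and Fubini's theorem, almost surely $A\in L^2_{\rm loc}(\R)$, and for a.e.\ $t$ the matrix $A(t)$ is traceless with $\omega_{A(t)}=f(a)$. Also, for each $t$ the function $f(a)$ is almost surely invariant under $F_t$. Let $\xi$ solve $\xi'=A\xi$, $\xi(0)=(1,0)$, and let $\vartheta_\tau$ be the increment of $\arg\xi$ over $[0,\tau]$.

\begin{lemma}\label{zero}
For every $\tau>0$ we have $\big|\E[f(a)\,\vartheta_\tau]\big|\le\pi\|\omega_0\|_{L^\infty}$.
\end{lemma}

\begin{proof}
Fix $\tau$ and write $F=F_\tau$, $W=W^f_\tau(a,\cdot)$ and $\vartheta=\vartheta_\tau$. We will approximate $\vartheta$, up to an error $\pi$, by functions of the form $Q\circ F-Q$.

{\bf Step 1: linearization.} For $\rho>0$ define
\[
H(f,a):=\sup_{\zeta\ne0}\frac{|u_f(a+\zeta)-u_f(a)|}{|\zeta|},\qquad
\epsilon_\rho(f,a):=\sup_{0<|\zeta|\le\rho}\frac{|u_f(a+\zeta)-u_f(a)-\nabla u_f(a)\zeta|}{|\zeta|}.
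\]
By Morrey's inequality, $H^3$ is bounded by a constant times the maximal function of $|\nabla u_f|^3$. Hence $\|H(f,\cdot)\|_{L^4(M)}\lesssim1$. Functions in $W^{1,4}_{\rm loc}(\R^2)$ are differentiable almost everywhere \cite{EG}. So for a.e.\ $a$ we have $\epsilon_\rho\le2H$, and $\epsilon_\rho\downarrow0$ as $\rho\downarrow0$. By (b) and invariance, $H_\tau:=\int_0^\tau H\circ F_t\,dt$ belongs to $L^1(\mu)$, and $\int_0^\tau\epsilon_\rho\circ F_t\,dt\to0$ almost surely.

Let $Z(t)=Z_t^f(a,\zeta)$. Then $|Z'|\le(H\circ F_t)|Z|$, so $|Z(t)|\le\rho:=|\zeta|e^{H_\tau}$ on $[0,\tau]$, and
\begin{equation}\label{Wb}
|W(\zeta)|\le H_\tau\quad\text{for all }\zeta\neq0,\qquad|\vartheta|\le H_\tau.
\end{equation}
Let $\xi_\zeta$ solve $\xi_\zeta'=A\xi_\zeta$, $\xi_\zeta(0)=\zeta$. By Gronwall's inequality, on $[0,\tau]$,
\[
|Z(t)-\xi_\zeta(t)|\le|\zeta|e^{2H_\tau}\int_0^\tau\epsilon_\rho\circ F_s\,ds,\qquad|\xi_\zeta(t)|\ge|\zeta|e^{-H_\tau}.
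\]
Thus $W(\zeta)$ differs from the increment of $\arg\xi_\zeta$ by $o(1)$ as $\zeta\to0$. By the observation after \eqref{angle}, almost surely
\begin{equation}\label{Wlim}
\limsup_{\zeta\to0}|W(\zeta)-\vartheta|\le\pi.
\end{equation}

{\bf Step 2: quantiles of the winding.} We construct real valued Borel functions $Q_j$, $j\ge1$, such that almost surely
\begin{equation}\label{Q}
|Q_j\circ F-Q_j|\le H_\tau,\qquad\limsup_{j\to\infty}|Q_j\circ F-Q_j-\vartheta|\le\pi.
\end{equation}
By (P1) every set $\{|\zeta|<r\}$ has positive $m$-measure. So we may define
\[
k(m):=\lim_{r\to0}\ \big(\text{the $m$-essential supremum of $w$ on }\{|\zeta|<r\}\big)\in[-\infty,\infty].
\]
Since $Z_\tau^f(a,\cdot)$ is a homeomorphism fixing $0$, the value $k\circ F$ is given by the same formula with $w+W$ in place of $w$. By \eqref{Wb}, the three events $\{|k|<\infty\}$, $\{k=\infty\}$ and $\{k=-\infty\}$ are almost surely invariant under $F$. We treat them separately.

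{\it Case I: $|k|<\infty$.} We take $Q_j:=k$. Then \eqref{Q} follows from \eqref{Wb} and \eqref{Wlim}.

{\it Case II: $k=\infty$.} Let $G(s):=m(\{w>s\})$ and $G^\ast(s):=m(\{w+W>s\})$. By (P1) and (P2), $G(s)\to\infty$ as $s\to-\infty$ and $G(s)\to0$ as $s\to\infty$. Therefore
\[
Q_j:=\inf\{s:G(s)\le1/j\}
\]
is finite, and $Q_j\circ F=\inf\{s:G^\ast(s)\le1/j\}$. The first bound in \eqref{Q} follows from \eqref{Wb}. Since $k=\infty$, both $G$ and $G^\ast$ are positive everywhere. Hence $Q_j$ and $Q_j\circ F$ tend to infinity with $j$.

Let $\sigma>\pi$. By \eqref{Wlim} there is $r>0$ such that $|W-\vartheta|\le\sigma$ for $0<|\zeta|<r$. By (P2) and \eqref{Wb}, both $w$ and $w+W$ are essentially bounded on $\{|\zeta|\ge r\}$. So their high superlevel sets lie in $\{|\zeta|<r\}$, up to null sets. It follows that for all sufficiently large $s$,
\[
G(s-\vartheta+\sigma)\le G^\ast(s)\le G(s-\vartheta-\sigma).
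\]
Consequently $|Q_j\circ F-Q_j-\vartheta|\le\sigma$ for all large $j$, which gives the second bound in \eqref{Q}.

{\it Case III: $k=-\infty$.} Now $m(\{-w>s\})>0$ for all $s$. We take $Q_j:=-\inf\{s:m(\{-w>s\})\le1/j\}$ and apply the argument of Case II to $-w$, $-W$ and $-\vartheta$.

{\bf Step 3: conclusion.} Let $Q_j^L:=\max\{-L,\min\{Q_j,L\}\}$. Since $f(a)$ is bounded and invariant, $\E[f(a)(Q_j^L\circ F-Q_j^L)]=0$. Moreover $|Q_j^L\circ F-Q_j^L|\le H_\tau$. Letting $L\to\infty$ we get $\E[f(a)(Q_j\circ F-Q_j)]=0$. Hence
\[
\big|\E[f(a)\vartheta]\big|\le\|\omega_0\|_{L^\infty}\,\E\,|Q_j\circ F-Q_j-\vartheta|.
\]
The integrand on the right is at most $2H_\tau$. The lemma follows from \eqref{Q} and Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{damp} (iii)]
Suppose that \eqref{IDmean} fails, and let $\mu$ be given by Lemma \ref{KB}. Put $e=\xi/|\xi|$. By (b), invariance and \eqref{null1}, for every $t$ we have
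\[
\E\det A(t)=0,\qquad\E|A(t)|^2\le\|\omega_0\|_{L^\infty}^2.
\]
The number $\beta:=\E|\det A(t)|$ does not depend on $t$, and $\beta^2\le\|\omega_0\|^2_{L^\infty}\E|A(t)e(t)|^2$ by \eqref{alg1}. Using \eqref{angle}, \eqref{alg1} and Lemma \ref{zero}, we obtain
\[
\tau\beta^2\le\|\omega_0\|_{L^\infty}^2\int_0^\tau\E|A(t)e(t)|^2\,dt=\|\omega_0\|_{L^\infty}^2\,\E[f(a)\vartheta_\tau]\le\pi\|\omega_0\|_{L^\infty}^3.
\]
Since $\tau$ is arbitrary, $\beta=0$. By (b) and \eqref{null1}, $u_f^y=0$ almost surely. This contradicts (c).
\end{proof}

\section{Bounds on the vorticity contours}

Throughout this section $\omega_0$ satisfies Assumption \ref{Ray}.

\subsection{Structure of the level sets}
We can cover $M$ by finitely many rectangles, on each of which one partial derivative of $\omega_0$ is bounded away from zero. It follows that there is $K<\infty$ such that every level set of $\omega_0$ has length at most $K$, and
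\begin{equation}\label{dens}
\int_Mg(\omega_0(a))\,da\le K\int_\R g(c)\,dc\qquad\text{for all Borel }g\ge0.
\end{equation}

We call $c$ \emph{regular} if it is not a critical value of the restriction of $\omega_0$ to either wall, and we call $a\in M$ regular if $\omega_0(a)$ is regular. The regular values form an open set of full measure, by Sard's theorem in one dimension. By \eqref{dens} almost every point is regular.

For regular $a$, let $\gamma_a$ be the component of $\{\omega_0=\omega_0(a)\}$ which contains $a$. It is either an \emph{arc}, which meets the walls transversally at its two endpoints and nowhere else, or a simple closed curve in the interior. A closed $\gamma_a$ cannot bound a disc, since the disc would contain a critical point. So it goes once around the channel, and we call it a \emph{loop}.

Let $\ell_t(c)$ be the length of $\{\omega(t)=c\}$. By \eqref{dens} and the coarea formula,
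\begin{equation}\label{coarea}
\int_M\ell_t(\omega_0(a))\,da\le K\|\nabla\omega(t)\|_{L^1}.
\end{equation}

\subsection{Length controls the winding of pairs}

\begin{lemma}\label{jordan}
Let $\Gamma$ be a simple piecewise $C^1$ arc of length $L$ in $\R^2$, and let $z\notin\Gamma$. If both endpoints of $\Gamma$ are at distance at least $r$ from $z$, then the winding of $\Gamma$ about $z$ is at most $15L/r$ in absolute value.
\end{lemma}

\begin{proof}
Consider the maximal subarcs which lie in the open disc of radius $r$ about $z$ and meet the disc of radius $r/2$. Each has length at least $r$, so there are at most $L/r$ of them. Each can be completed to a Jordan curve by an arc of the circle of radius $r$, so its winding is at most $4\pi$ in absolute value. The rest of $\Gamma$ stays at distance at least $r/2$ from $z$ and contributes at most $2L/r$.
\end{proof}

\begin{lemma}\label{pair}
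For all regular $a$ and all $t\ge0$ we have $\Lambda_t(a)\lesssim\big(1+\ell_t(\omega_0(a))\big)^2$.
\end{lemma}

\begin{proof}
We work in $\wM$. By continuity it suffices to bound $W_t(a,\zeta)$ when $z:=a+\zeta$ is an interior point with $\omega_0(z)\ne\omega_0(a)$. Put $L:=\ell_t(\omega_0(a))$ and $r:=\min\{1,|Z_t(a,\zeta)|\}$.

Let $\Gamma$ be a subarc of the lift of $\gamma_a$, from $a$ to a point $p$ chosen below. Let $V_s$ be the winding of $\Phi_s(\Gamma)$ about $\Phi_s(z)$. A continuous branch of $\arg(\Phi_s(q)-\Phi_s(z))$ exists for $(s,q)\in[0,t]\times\Gamma$. Hence
\begin{equation}\label{homot}
W_t(a,\zeta)=W_t(p,z-p)-V_t+V_0.
\end{equation}

The tangent direction of the level curves of $\omega_0$ is uniformly continuous. So there is $r_0>0$ such that each piece of such a curve of length at most $r_0$ is a graph over some line. The winding of a graph about any point is less than $2\pi$. Therefore
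\begin{equation}\label{init}
\text{a piece of $\Gamma$ of length $l$ has winding at most $2\pi(1+l/r_0)$ about $z$.}
\end{equation}

{\it Case I: $\gamma_a$ is an arc.} Let $p$ be one of its endpoints. The vector $\Phi_s(z)-\Phi_s(p)$ stays in a half plane, so $|W_t(p,z-p)|\le\pi$. By \eqref{init}, $|V_0|\lesssim1$. Extend $\Phi_t(\Gamma)$ beyond $\Phi_t(p)$ by a vertical segment of length one outside $\wM$. The segment has winding at most $\pi$ about $\Phi_t(z)$, and Lemma \ref{jordan} applies to the extended arc. Thus $|V_t|\le\pi+15(L+1)/r$.

{\it Case II: $\gamma_a$ is a loop.} Let $p=a+(2\pi n,0)$ with $n$ large. Then $x(\Phi_s(p))>x(\Phi_s(z))$ for $s\in[0,t]$, so $|W_t(p,z-p)|\le\pi$. The arc $\Phi_t(\Gamma)$ consists of $n$ translates of a piece of length at most $L$, starting at the points $\Phi_t(a)+(2\pi j,0)$, $0\le j<n$. Call the $j$-th piece near if
\[
|x(\Phi_t(a))+2\pi j-x(\Phi_t(z))|\le L+1.
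\]
The near pieces are consecutive, and there are $O(1+L)$ of them. Each of the other pieces lies in one of the half planes $\pm(x-x(\Phi_t(z)))\ge1$, with the minus sign before the near pieces and the plus sign after them. So the other pieces contribute at most $2\pi$ in total. For $n$ large, the union of the near pieces, if nonempty, is a simple arc whose endpoints are at distance at least $r$ from $\Phi_t(z)$. By Lemma \ref{jordan}, $|V_t|\lesssim(1+L)^2/r$. The same decomposition at time $0$, with \eqref{init} in place of Lemma \ref{jordan}, gives $|V_0|\lesssim1$.

In both cases \eqref{homot} gives $r|W_t(a,\zeta)|\lesssim(1+L)^2$.
\end{proof}

\subsection{Curvature controls the tangent angle}

\begin{lemma}\label{curv}
Assume that $\omega_0\in C^2(M)$, and take $e_0=\nabla^\perp\omega_0/|\nabla\omega_0|$ in \eqref{Theta}. Then
\[
\|\Theta(t)\|_{L^1}\lesssim1+\|\nabla^2\omega(t)\|_{L^1}.
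\]
\end{lemma}

\begin{proof}
Let $\kappa_t(c)$ be the total absolute curvature of $\{\omega(t)=c\}$. The curvature of a level curve is at most $|\nabla^2\omega|/|\nabla\omega|$. So by \eqref{dens} and the coarea formula, $\int_M\kappa_t(\omega_0(a))\,da\le K\|\nabla^2\omega(t)\|_{L^1}$. It suffices to show that for regular $a$ and $c=\omega_0(a)$,
\begin{equation}\label{curv1}
|\Theta(t,a)|\le2\pi+\kappa_t(c)+\kappa_0(c).
\end{equation}
By \eqref{transp}, $\Theta(\cdot,a)$ is the increment of the tangent angle of $\Phi_t(\gamma_a)$ at $\Phi_t(a)$. If $\gamma_a$ is an arc with endpoint $p$, then $|\Theta(t,a)-\Theta(t,p)|\le\kappa_t(c)+\kappa_0(c)$, and \eqref{curv1} follows from \eqref{wall}.

For a loop we use the classical secant argument from the proof of the Umlaufsatz. Let $\Gamma_0:\R\to\wM$ be a regular parametrization of the lift of $\gamma_a$ with $\Gamma_0(s+1)=\Gamma_0(s)+(2\pi,0)$, and let $\Gamma_t=\Phi_t\circ\Gamma_0$. The direction of $\Gamma_t(s')-\Gamma_t(s)$, for $s<s'$, extends continuously to $s=s'$ as the tangent direction. It has a continuous argument $\sigma(t,s,s')$ on the convex set $\{s\le s'\}$, which we normalize by $\sigma(t,s,s+1)=0$. Then $\sigma(t,s+1,s'+1)=\sigma(t,s,s')$.

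Let $\Gamma_t(s_\ast)$ be a highest point of $\Gamma_t$. All secants from this point lie in the closed lower half plane. Hence $\sigma(t,s_\ast,s')\in[-\pi,0]$ for $s'\in[s_\ast,s_\ast+1]$. In particular $|\sigma(t,s_\ast,s_\ast)|\le\pi$, and therefore $|\sigma(t,s,s)|\le\pi+\kappa_t(c)$ for all $s$. Since $\Theta(t,\Gamma_0(s))=\sigma(t,s,s)-\sigma(0,s,s)$, we obtain \eqref{curv1}.
\end{proof}

\subsection{The contours cannot become horizontal}

\begin{lemma}\label{defect}
Assume that $\omega_0$ is constant on each wall. Then for every interior point $a$ the level set through $a$ is a single loop $\gamma_a$. Let $2\pi Y(a)$ be the area below $\gamma_a$. Then $Y$ is uniformly distributed on $[0,1]$, and the number
\begin{equation}\label{m}
\mathfrak m:=\int_M\big(Y(a)-y(a)\big)\,\omega_0(a)\,da
\end{equation}
vanishes only if $\omega_0$ is independent of $x$.
\end{lemma}

\begin{proof}
There are no interior extrema. So, changing the sign of $\omega_0$ if necessary, its values $c_0$ on $\{y=0\}$ and $c_1$ on $\{y=1\}$ satisfy $c_0<\omega_0<c_1$ in the interior. Every interior level set is then a union of loops. It consists of one loop, because two loops would bound an annulus containing an extremum. Thus $2\pi Y(a)=|\{\omega_0<\omega_0(a)\}|$, and $Y$ is uniformly distributed by \eqref{dens}.

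For $c\in(c_0,c_1)$, let $E_c$ be the strip $\{y>y_c\}$ which has the same area as $\{\omega_0>c\}$. Since $\int_M(Y-y)=0$, the layer cake formula gives
\[
\mathfrak m=\int_{c_0}^{c_1}\int_{\{\omega_0>c\}}(Y-y)\,da\,dc=\int_{c_0}^{c_1}\Big(\int_{E_c}y-\int_{\{\omega_0>c\}}y\Big)\,dc.
\]
The expression in parentheses is nonnegative. It vanishes only if $\{\omega_0>c\}=E_c$ up to a null set.
\end{proof}

For regular $a$, let $h_t(a)$ be the length of the interval $y(\Phi_t(\gamma_a))$.

\begin{lemma}\label{flat}
If $h_{t_n}\to0$ in measure on $M$ for some sequence of times $t_n$, then $\omega_0$ is independent of $x$.
\end{lemma}

\begin{proof}
Let $E$ be the set of regular points which lie on arcs. If $a\in E$ and $h_{t_n}(a)<h$, then $\Phi_{t_n}(a)$ is within distance $h$ of a wall. Hence $|E|\le4\pi h$ for every $h>0$, and $|E|=0$. If $\omega_0$ were not constant on a wall, then some point of this wall would be regular, and a neighborhood of that point in $M$ would lie in $E$. So $\omega_0$ is constant on each wall.

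The area below $\Phi_t(\gamma_a)$ is $2\pi Y(a)$ for all $t$. Therefore $|y(\Phi_t(a))-Y(a)|\le h_t(a)$. By \eqref{mom},
\[
\int_My\,\omega_0=\int_My(\Phi_{t_n}(a))\,\omega_0(a)\,da\longrightarrow\int_MY\omega_0.
\]
Thus $\mathfrak m=0$, and Lemma \ref{defect} applies.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Proof of \eqref{fil}}
Suppose that for some $N$ the closed set
\[
\mathcal T:=\{t\ge0:\|\nabla\omega(t)\|_{L^1}\le N\}
\]
has positive upper density $\delta$. We show that for every $h\in(0,1)$ there is a time $t$ such that
\begin{equation}\label{goal}
|\{a:h_t(a)\ge h\}|\le h.
\end{equation}
By Lemma \ref{flat}, this contradicts the hypothesis that $\omega_0$ depends on $x$.

{\bf Step 1: the limiting shear flows.} By Lemma \ref{pair} and \eqref{coarea}, condition \eqref{tight} holds on $\mathcal T$. Theorem \ref{damp} (iii) then shows that every measurable subset of $\mathcal T$ of positive upper density contains a sequence $t_n\to\infty$ with $d(\omega(t_n))\to0$.

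Let $\mathcal S$ be the set of functions on $M$ which depend only on $y$, have the same distribution as $\omega_0$, and have total variation at most $N$. This set is compact in $L^1$. After passing to a subsequence, any sequence $\omega(t_n)$ as above converges in $L^1$ to an element of $\mathcal S$.

For $f\in\mathcal S$ write $u_f=(b_f(y),0)$. By \eqref{dens}, $b_f'=-f\ne0$ almost everywhere, so $b_f$ is not constant on any interval. By compactness there is $\beta>0$ such that
\begin{equation}\label{twist}
{\rm osc}_I\,b_f\ge\beta\qquad\text{for all }f\in\mathcal S\text{ and all intervals }I\subset[0,1]\text{ with }|I|\ge h.
\end{equation}

{\bf Step 2: choice of times.} Let $\tau_0:=(2KN+1)/(h\beta)$ and $\tau_1:=2\tau_0/\delta$, and set
\[
\mathcal T_1:=\{t\in\mathcal T:\ \mathcal T\cap[t+\tau_0,t+\tau_1]\neq\emptyset\}.
\]
Two points of $\mathcal T\setminus\mathcal T_1$ at distance at most $\tau_1$ are at distance less than $\tau_0$. So $\mathcal T\setminus\mathcal T_1$ has upper density at most $\tau_0/\tau_1=\delta/2$, and $\mathcal T_1$ has positive upper density. By Step 1 there are $t_n\in\mathcal T$ and $s_n\in[\tau_0,\tau_1]$ such that $t_n+s_n\in\mathcal T$ and $\omega(t_n)\to f\in\mathcal S$ in $L^1$.

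{\bf Step 3: stretching by the shear.} By \eqref{cont}, the flow from time $t_n$ to time $t_n+s_n$ differs from the map $(x,y)\mapsto(x+s_nb_f(y),y)$ by $o(1)$, uniformly on $\wM$.

Let $a$ be regular and $c=\omega_0(a)$. Let $\Gamma$ be a lift of $\gamma_a$ if $\gamma_a$ is an arc, and one period of the lift if it is a loop. For $p,q\in\Gamma$ we have $|x(\Phi_t(p))-x(\Phi_t(q))|\le\ell_t(c)$ at all times. Using this at times $t_n$ and $t_n+s_n$, we get
\[
s_n\big|b_f(y(\Phi_{t_n}(p)))-b_f(y(\Phi_{t_n}(q)))\big|\le\ell_{t_n}(c)+\ell_{t_n+s_n}(c)+o(1),
\]
uniformly in $a,p,q$. If $h_{t_n}(a)\ge h$, then by \eqref{twist} we can choose $p,q$ so that the left side is at least $\tau_0\beta$. By \eqref{coarea} and Chebyshev's inequality,
\[
|\{a:h_{t_n}(a)\ge h\}|\le\frac{2KN+o(1)}{\tau_0\beta}.
\]
This is at most $h$ for large $n$, which proves \eqref{goal}.

\subsection{Proof of \eqref{noret}}
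Suppose that $\|\omega(t_n)\|_{H^2}$ is bounded along a sequence $t_n\to\infty$. By Lemma \ref{curv} and Theorem \ref{damp} (i), $d(\omega(t))\to0$. The embedding $H^2(M)\subset C(M)$ is compact. So along a subsequence, $\omega(t_n)$ converges uniformly to a continuous function $f=f(y)$ with the same distribution as $\omega_0$. By \eqref{dens}, $f$ is not constant on any interval.

The vorticity $\omega(t_n)$ is constant on $\Phi_{t_n}(\gamma_a)$. Hence the oscillation of $f$ on the interval $y(\Phi_{t_n}(\gamma_a))$ is at most $2\|\omega(t_n)-f\|_{L^\infty}$. It follows that $h_{t_n}(a)\to0$ for every regular $a$. Lemma \ref{flat} gives a contradiction.

\subsection{Proof of \eqref{rate}}
Take $e_0=\nabla^\perp\omega_0/|\nabla\omega_0|$. By \eqref{transp} we have $\mathcal D(t)=\int_M|(\nabla u)e|^2$, where $e=\nabla^\perp\omega/|\nabla\omega|$ is the unit tangent to the contours. We bound $\mathcal D$ from below in terms of the number $\mathfrak m\ne0$ from Lemma \ref{defect}.

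Let $C(a)$ be the circulation of $u(t)$ along $\Phi_t(\gamma_a)$, oriented in the direction of increasing $x$, and let $C_0:=\int_\T u^x(t,x,0)\,dx$. By Stokes' theorem,
\[
C(a)=C_0-\int_{\{Y<Y(a)\}}\omega_0,\qquad\int_\T u^x(t,x,y_0)\,dx=C_0-\int_{\{y<y_0\}}\omega(t).
\]
We integrate the first identity in $a$ and the second in $y_0$. Using the uniform distribution of $Y$ and \eqref{mom}, we obtain
\begin{equation}\label{mid}
\mathfrak m=\int_M\Big[\frac{C(a)}{2\pi}-u^x(t,\Phi_t(a))\Big]\,da.
\end{equation}

The integrand in \eqref{mid} is bounded, uniformly in $t$. Also, with $c=\omega_0(a)$,
\[
\big|C(a)-2\pi u^x(t,\Phi_t(a))\big|=\Big|\oint_{\Phi_t(\gamma_a)}\big(u-u(t,\Phi_t(a))\big)\cdot dz\Big|\le\ell_t(c)\int_{\{\omega(t)=c\}}|(\nabla u)e|\,d\ell.
\]
Let $L:=C_1\|\nabla\omega(t)\|_{L^1}$. By \eqref{coarea}, if $C_1=C_1(\omega_0)$ is large enough then the points with $\ell_t(\omega_0(a))>L$ contribute at most $|\mathfrak m|/2$ to \eqref{mid}. For the other points we use the last bound, \eqref{dens} and the coarea formula. This gives
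\[
|\mathfrak m|\lesssim L\int_M|(\nabla u)e|\,|\nabla\omega|\lesssim\|\nabla\omega(t)\|_{L^2}^2\,\mathcal D(t)^{1/2}\lesssim\|\omega(t)\|_{H^2}\,\mathcal D(t)^{1/2}.
\]
In the last step we used $\|\nabla\omega\|_{L^2}^2\lesssim\|\omega\|_{L^2}\|\omega\|_{H^2}$.

Let $N(t):=\sup_{s\le t}\|\omega(s)\|_{H^2}$, and note that $N(t)\ge\|\omega_0\|_{L^2}>0$. By Proposition \ref{mono} and Lemma \ref{curv},
\[
\frac{t}{N(t)^2}\lesssim\int_0^t\mathcal D(s)\,ds=\int_M\omega_0\,\Theta(t)\,da\lesssim N(t).
\]
This proves \eqref{rate} and completes the proof of Theorem \ref{main}. \qed

\end{document}
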